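\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Case}[2]{\smallbreak\noindent\underline{\textbf{Case #1}}\ #2\smallbreak}
\newcommand{\Claim}[2]{\smallbreak\noindent\underline{Claim #1.}\ \emph{#2}\smallbreak}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{The structure of planar sets with few directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a set of $n$ points in the real plane, at most half of them on any line, with at most $Kn$ directions. We show that $|S-S|\le K^Cn$, or $S$ lies on $K^C$ concurrent lines and has small multiplicative doubling along them, or all but $K^C$ of its points lie on a conic and have small doubling for its group law. The constant $C$ is absolute, and $K\ge2$ may depend on $n$. Each of the three conditions in turn allows only $K^{O(1)}n$ directions, so this solves the inverse slope problem with polynomial bounds.
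\end{abstract}

\maketitle

\section{Introduction}

In 1982, answering a question of Scott~\cite{Scott}, Ungar~\cite{Ungar} showed that $n$ non-collinear points of $\R^2$ span at least $2\lfloor n/2\rfloor$ directions. The \emph{inverse slope problem} asks which sets come within a factor $K$ of this bound.

There are three natural constructions. A set $S$ has at most $|S-S|$ directions, so a square grid, or any generalized arithmetic progression of bounded rank, has $O(n)$ of them. One can also place geometric progressions with a common ratio on a few concurrent lines. Finally, one can take a progression for the group law of a conic, a regular polygon for instance.

Most of what is known in the other direction concerns the last example. Among sets with no three points on a line, Jamison~\cite{Jamison} classified those with $n$ directions and Pilatte~\cite{Pilatte} those with $n+1$. For $n\ge7$ they all come from affinely regular polygons. Elekes~\cite{Elekes3} conjectured that a large set with $Kn$ directions has many points on a possibly degenerate conic, and later suggested that there may be $n^{\alpha(K)}$ of them~\cite{ElekesSurvey}. Sets lying on an algebraic curve were treated in~\cite{ElekesSzabo,RSS}, and Solymosi~\cite{Solymosi} proved that a set in convex position with $Kn$ directions has a positive proportion of its points on a conic. On the related problem of collinear triples, Green and Tao~\cite{GreenTao} described the sets with $O(n)$ ordinary lines, and the recent preprint~\cite{Triples} finds a rich cubic in any set with quadratically many collinear triples and boundedly many points on a line. The hypotheses of all these theorems exclude grids. As far as we know, no additive structure had been obtained for general planar sets with few directions.

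We prove that the three constructions are the only ones, with losses polynomial in $K$ and with no relation assumed between $K$ and $n$ (Theorem~\ref{thm:main}). The heart of the matter is Theorem~\ref{thm:dichotomy}: \emph{if $S$ has at most $Kn$ directions, then some conic contains $n/K^C$ of its points, or $|S-S|\le K^Cn$.} The strong form of Elekes's conjecture follows. So does the fact that a set with no repeated differences has $n^{1+c}$ directions unless it is concentrated on a conic.

Here is the plan. We cut the list of slopes into windows of length $M$, and the pairs of points into complete bipartite \emph{cells} with about $M$ points on each side. Pigeonholing and rigidity show that a few points taken from a small cell have many homothetic copies in $S$. We carry this information to large cells, and then show that the homotheties are translations. Translations inside the cells finally reduce the number of lengths that occur in a typical direction, and this last step can be iterated.

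Several ingredients are borrowed. We sweep through the slopes as Goodman and Pollack do~\cite{GoodmanPollack}. Pigeonholing on nearby points to find configurations on a conic is Solymosi's method~\cite{Solymosi}. Lemma~\ref{lem:rigid} is a relative of a theorem of Bolker and Roth~\cite{BolkerRoth}, proved by a lifting in the style of Elekes and Sharir~\cite{ElekesSharir}. Lemma~\ref{lem:step} uses range trees and partitions with low crossing number~\cite{deBerg,ChazelleWelzl}. The passage from homotheties to translations rests on a theorem of Murphy~\cite{Murphy}.

\section{Results}

\subsection{Preliminary Remarks}

A \emph{homothety} is a map $p\mapsto\lambda p+v$ with $\lambda>0$. We write $G_o$ for the group of homotheties fixing $o\in\R^2$, and $G_\infty$ for the group of translations. For a tuple $x$ of points, the \emph{shape} $[x]$ is its class modulo homotheties, and $\langle x\rangle$ is its class modulo translations.

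We will use Ruzsa's inequality $|X-Y||U|\le|X-U||Y-U|$ (see~\cite{TaoVu}) and the Szemer\'edi--Trotter theorem~\cite{ST}: given $m$ lines and $k\ge2$, only $O(m^2/k^3+m/k)$ points lie on at least $k$ of them, and dually.

Our first lemma says that three typical points of a set, together with its slopes, almost determine the set.

\begin{lemma}\label{lem:container}
Let $X$ be a set of at most $N$ points and $w$ a set of at most $N$ slopes, $N\ge2$. For $p\in X$, let $R(p)$ be a set of points $q\ne p$ such that $pq$ has slope in $w$. For $y\in X^j$, let $Q(y)$ be the set of $q\in\bigcap_iR(y_i)$ for which the lines $qy_i$ are not all equal. Then $\sum_{y\in X^3}|Q(y)|=O(N^4\log N)$. If $|R(p)|\le\Lambda N$ for all $p$, where $\Lambda\ge2$, then
\[\sum_{y\in X^3}|Q(y)|=O(N^4\log\Lambda),\qquad\sum_{y\in X^2}|Q(y)|=O\big(N^3\sqrt{\Lambda\log\Lambda}\big).\]
\end{lemma}

When each $R(p)$ is as large as possible, we write $Q_w(y)$ for $Q(y)$. Note that $Q_w(gy)=gQ_w(y)$ for every homothety $g$.

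\begin{proof}
Put $X_q=\{p:q\in R(p)\}$. Let $m_q$ be the largest number of points of $X_q$ on a line through $q$, and let $k_q=|X_q|-m_q$. Then $q\in Q(y)$ for at most $j(m_q+k_q)^{j-1}k_q$ tuples $y\in X^j$.

We have $\sum m_q^2k_q\le2N^4$. Indeed, choose $p,p'\in X_q$ on the fullest line and $p''\in X_q$ off it. If $p\ne p'$, then $q$ is determined by these three points and one slope. If $p=p'$, it is determined by two points and two slopes.

Next, for $1\le k\le N$, we show that $O(N^4/k^3)$ points have $k_q\ge k$. There are $O(\sqrt N)$ lines with more than $\sqrt N$ points of $X$, and we may discard their $O(N)$ intersection points. For $2^i\le\sqrt N$, the set $\mathcal L_i$ of lines with slope in $w$ and at least $2^i$ points of $X$ has size $O(N^2/8^i)$. Among the lines joining $q$ to $X_q$, set aside one with the most points of $X$. The others contain at least $k$ points in total, and at most $\sqrt N$ each. So for some $i$, a positive number $\Omega(k2^{-3i/2})$ of them lie in $\mathcal L_i$, and so does the line set aside. By Szemer\'edi--Trotter, this happens for $O(2^{-3i/2}N^4/k^3)$ points $q$. Now sum over $i$.

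Thus each dyadic range of $k_q$ contributes $O(N^4)$ to $\sum k_q^3$, which gives the first bound. If $|R(p)|\le\Lambda N$, then $\sum k_q\le\Lambda N^2$, so the points with $k_q\le N/\sqrt\Lambda$ contribute at most $N^4$ altogether. This gives the second bound. The third follows by Cauchy--Schwarz from our bounds on $\sum k_q$ and $\sum(m_q+k_q)^2k_q$.
\end{proof}

\begin{lemma}\label{lem:rigid}
Consider tuples $(a_1,\dots,a_4,b_1,\dots,b_4)$ that lie on no non-degenerate conic and for which the $16$ lines $a_ib_j$ are distinct. Those for which these lines have prescribed slopes have at most four shapes.
\end{lemma}

\begin{proof}
Put two such tuples in parallel planes of projective $3$-space, and draw the lines $\alpha_i=a_ia_i'$ and $\beta_j=b_jb_j'$. Every $\alpha_i$ meets every $\beta_j$. Suppose that two of the $\alpha_i$ meet. No $\beta_j$ lies in their plane, so all the $\beta_j$ pass through their common point, and then so do all the $\alpha_i$. The tuples then differ by a map $p\mapsto\lambda p+v$ with $\lambda\ne0$. The same holds if two of the $\beta_j$ meet.

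Otherwise, the $\alpha_i$ and the $\beta_j$ belong to the two rulings of a smooth quadric. Its sections by our planes are degenerate, so each consists of one line of each ruling. Hence $a_1a_2$ and $b_1'b_2'$ belong to opposite rulings and meet, that is, $a_1a_2\parallel b_1'b_2'$. Also $a_1a_2\nparallel a_1'a_2'$, as $\alpha_1$ and $\alpha_2$ are skew. Three tuples cannot be pairwise in this situation, because we would get $a_1a_2\parallel b_1''b_2''\parallel a_1'a_2'$. The sign of $\lambda$ accounts for the remaining factor $2$.
\end{proof}

Recall that a non-degenerate conic in $\R^2$ is an abelian group in which $p+q=p'+q'$ exactly when $pq\parallel p'q'$ \cite[Chapter~1]{PS}. The translations of this group extend to affine maps of the plane, as one checks on $x^2+y^2=1$, $xy=1$ and $y=x^2$.

\begin{lemma}\label{lem:conic}
Let $X,Y$ lie on a non-degenerate conic $\mathcal C$, with $|X|,|Y|\ge N/\kappa\ge100$, and let $Q$ be disjoint from $\mathcal C$. If the lines joining $X$ to $Y\cup Q$ have at most $N$ directions, then $|Q|=O(\kappa^{10})$.
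\end{lemma}

\begin{proof}
Take $\lfloor|X|/5\rfloor$ disjoint arcs of the projective closure of $\mathcal C$, each containing five points of $X$. Fix $p\in Y\cup Q$. The lines through $p$ in the given directions meet $\mathcal C$ at most $2N$ times. So three quarters of the arcs avoid $p$ and meet $O(\kappa)$ of these lines, which are cyclically consecutive. Consequently there are $\Omega(|X||Y||Q|)$ triples $(\text{arc},b,q)$, with $b\in Y$ and $q\in Q$, for which the directions from $b$ and $q$ to the five points $a_i$ of the arc form one of $O(N^2\kappa^8)$ patterns.

It remains to see that a pattern occurs at most twice. For two triples with the same pattern, $a_i'+b'=a_i+b$. So $a_i'=\rho(a_i)$, where the affine map $\rho$ extends a translation of $\mathcal C$. The polynomial $p\mapsto\det(p-q,\rho(p)-q')$ has degree at most $2$ and vanishes at five points of $\mathcal C$ and at $q$. It is therefore zero. Hence the linear part of $\rho$ is scalar and $q'=\rho(q)$. Thus $\rho$ is the identity or the symmetry about the center of $\mathcal C$, and it determines the second triple.
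\end{proof}

We quote two results on rich lines in grids. An affine bijection $g$ of $\R$ is \emph{$\alpha$-rich} for a finite set $Y$ if $|gY\cap Y|\ge\alpha|Y|$. A \emph{pencil} is a set of such maps whose graphs are parallel or concurrent.

\begin{proposition}\label{prop:rich}
There is an absolute constant $C$ such that, for any set $\Gamma$ of $\alpha$-rich maps:
\begin{enumerate}
\item[(a)] (Elekes) if $|\Gamma|\ge\alpha|Y|$, then $\Gamma$ contains a pencil of size $\Omega(\alpha^C|Y|)$;
\item[(b)] (Murphy) if $J$ is a positive integer and $(\alpha/2)^{2^J}\ge1/|Y|$, then $\Gamma$ contains a pencil of size $\Omega\big((\alpha/2)^{C2^J}|Y|^{-C/J}|\Gamma|\big)$.
\end{enumerate}
\end{proposition}

See \cite{Elekes1} and \cite[Theorems 5 and 4]{Murphy}. Part (a) is stated there for $|\Gamma|=|Y|$, and our form follows by passing to a random subset of $Y$.

\begin{lemma}\label{lem:cosets}
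There is $\delta_0>0$ such that the following holds for large $N$. Let $P\subset\R^2$ with $|P|\le N$, and call a homothety \emph{rich} if it maps at least $N^{1-\delta_0}$ points of $P$ into $P$.
\begin{enumerate}
\item[(a)] The rich homotheties are covered by $N^{1/200}$ cosets of the groups $G_o$, $o\in\R^2\cup\{\infty\}$.
\item[(b)] Let $\Gamma\subset G_o$ and $\Gamma'\subset G_{o'}$ have at least $N^{1/3}$ elements each. If $g'^{-1}g$ is rich for all $g\in\Gamma$ and $g'\in\Gamma'$, then $o=o'$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $N^4$ rich homotheties. Project $P$ generically to a line. The maps in a pencil then come from homotheties whose parameters $(\lambda,v)$ are collinear in $\R^3$, that is, from a coset. By Proposition~\ref{prop:rich}(b), with $J$ large and $\delta_0$ small, every set of rich homotheties has a proportion $N^{-1/400}$ in one coset. Removing cosets greedily gives (a).

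For (b), assume $|\Gamma|=|\Gamma'|=m$ and $o\ne o'$. The $m^2$ products are distinct. A coset that contains two products with the same $g'$ is $g'^{-1}G_o$, and so contains none with another $g'$. Hence every coset contains at most $m$ products, contradicting (a).
\end{proof}

\subsection{Random Edges and Their Cells}

Fix a small absolute constant $\delta\le\delta_0/10$, and then a much smaller $\varepsilon>0$. A large constant $C_0$ will be chosen last. Until Theorem~\ref{thm:dichotomy} is proved, $S$ is a set of $n$ points whose set of slopes $T$ has size at most $Kn$, $K\ge2$, and
\begin{equation}\tag{$*$}\label{star}
\text{every conic, degenerate or not, contains fewer than $n/K^{C_0}$ points of $S$.}
\end{equation}
In particular $n>K^{C_0}$. We may assume that the points of $S$ have distinct abscissas.

Call a slope \emph{special} if some line with that slope has at least $n^{1-2\delta}$ points of $S$. There are $O(n^{2\delta})$ special slopes. An \emph{edge} is a pair $(a,b)\in S^2$, with $a$ to the left of $b$, whose slope is not special. By Szemer\'edi--Trotter, $O(n^2/k+nm)$ pairs lie on lines with between $k$ and $m$ points. Taking $k=n^{1/4}$ and using \eqref{star}, we see that the proportion of pairs that are not edges tends to $0$ as $C_0\to\infty$.

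\emph{From now on, $(a,b)$ is a uniformly random edge and $d$ is its slope.} The same count gives
\begin{equation}\label{eq:light}
\mathbb P(\text{the line $ab$ has more than $k$ points of $S$})=O(1/k)\qquad(k\le n^{2\delta}).
\end{equation}

A \emph{scale} is a power of two $M\le n^{1-2\delta}$. Each statement about a scale is made for $M\ge K^{C_1}$, where $C_1$ depends on the statement and on $\delta,\varepsilon$, but not on $C_0$. Put
\[E=M^\varepsilon,\qquad L=M^\delta.\]
A statement holds \emph{w.h.p.} if it fails with probability $O(M^{-\eta})$ for some $\eta=\eta(\delta,\varepsilon)>0$. A statement made on an event only counts as failing when that event occurs. We write $X\lesssim Y$ if w.h.p. $X\le E^{O(1)}Y$, where the exponent does not depend on $\delta$ or $\varepsilon$. Thus $K\lesssim1$ and $\log M\lesssim1$, while $L$ is much larger than $E^{O(1)}$. We use Markov's inequality without comment.

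For discrete random variables, let $\#(X\mid Y)$ be the reciprocal of the conditional probability of the observed value of $X$, given the observed value of $Y$. It is a random variable, at least $1$. When $X$ is conditionally uniform on a set, it is the size of that set. We will constantly use the following pointwise forms of the entropy inequalities:
\begin{align}
\#(X,X'\mid Y)&=\#(X\mid Y)\,\#(X'\mid X,Y),\label{eq:chain}\\
\#(X\mid Y)&\lesssim1/\pi_Y(X),\label{eq:mass}\\
\#(X\mid Y)/\#(Y'\mid Y)\le\#(X\mid Y,Y')&\lesssim\#(X\mid Y).\label{eq:cond}
\end{align}
In \eqref{eq:mass}, $\pi_Y$ is any measure of mass at most $1$ determined by $Y$, and the proof is that $\pi_Y(X)\#(X\mid Y)$ has mean at most $1$. In particular, $\#(X\mid Y)\lesssim|Q|$ on the event $X\in Q$, if $Y$ determines the set $Q$. The first two rules imply the third.

Cut the ordered set $T$ into runs by removing the special slopes. Cut each run, from the left, into \emph{windows} of $M$ consecutive slopes, the last one possibly shorter. There are $O(Kn/M)$ windows, and those of different scales are nested. Surround the windows $w$ by disjoint intervals $[w^-,w^+]$ with $T\cap[w^-,w^+]=w$ and $w^\pm\notin T$.

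Let $r_t(p)$ be the number of points of $S$ strictly below the line of slope $t$ through $p$. Two points of $S$ are \emph{neighbors} for $w$ if their slope is in $w$, and $\deg_wp$ is the number of neighbors of $p$. As $t$ runs through $[w^-,w^+]$, the rank $r_t(p)$ varies by at most $\deg_wp$. Moreover, $(p,q)$ is an edge with slope in $w$ if and only if $r_{w^-}(p)<r_{w^-}(q)$ and $r_{w^+}(p)>r_{w^+}(q)$.

Let $w$ now be the window containing $d$. Partition $S$ into \emph{boxes} according to the two integers $\lfloor r_{w^\pm}(p)E^2/M\rfloor$. Let $A$ and $B$ be the boxes of $a$ and $b$, so that $|A|,|B|\le M$. The \emph{cell} of the edge is $Z=Z_M=(w,A,B)$. It is \emph{proper} if both integers are different for $A$ and $B$. In that case the edges with cell $Z$ are exactly the pairs of $A\times B$. The \emph{sample} $x=x_M=(a_1,\dots,a_4,b_1,\dots,b_4)$ consists of $(a_1,b_1)=(a,b)$ and independent uniform points $a_2,a_3,a_4\in A$ and $b_2,b_3,b_4\in B$. Given the edge, samples at different scales are independent. Primes refer to a second scale $M'$.

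\begin{lemma}\label{lem:cells}
Let $M^{1/3}\le M'\le M$ be scales.
\begin{enumerate}
\item[(a)] W.h.p., $Z$ is proper and $\deg_wa,\deg_wb\le E^2M$.
\item[(b)] Each of $\#(Z\mid w,a)$, $\#(Z\mid w,b)$, $\#(Z\mid Z')$ is $\lesssim1$, and $\#(Z\mid w)\lesssim n/M$.
\item[(c)] $|A\cap A'|,|B\cap B'|\gtrsim M'$. In particular $|A|,|B|\gtrsim M$.
\item[(d)] W.h.p., the lines $a_ib_j$ are distinct and $x$ lies on no non-degenerate conic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each window gives $O(nM/E^2)$ edges with an improper cell. A point has degree above $E^2M$ in at most $n/(E^2M)$ windows, and in each of them at most $EM$ of its edges lie on lines with at most $E$ points. Now use \eqref{eq:light}.

(b) By (a), the four ranks defining $Z$ are w.h.p. within $E^2M$ of $r_d(a)=r_d(b)$. So $\#(Z\mid Y)\lesssim1$ whenever $Y$ determines $w$, and determines $r_d(a)$ up to an error $\lesssim M$. For the last bound, take $Y=(w,\lfloor r_d(a)/M\rfloor)$.

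(c) For proper cells, $|A\cap A'|=\#(a\mid b,Z,Z')\ge\#(a\mid b)/\#(Z,Z'\mid b)\gtrsim n/(n/M')$.

(d) The first assertion follows from \eqref{eq:light} and (c). Call a proper cell \emph{conical} if a non-degenerate conic contains $M^{0.99}$ points of $A$ and as many of $B$. By Lemma~\ref{lem:conic}, this conic then contains all but $O(M^{0.1})$ points of $A\cup B$. Let $M^+$ be the largest scale not exceeding $M^{1+\delta}$. By (c), w.h.p. $Z_{M^+}$ is conical if $Z_M$ is. Iterate up to the largest scale; the failure probabilities sum to $O(M^{-\eta})$. A conical cell of the largest scale puts $n^{0.98}$ points on a conic. By Lemma~\ref{lem:conic}, all but $O(K^{10}n^{0.2})$ points of $S$ are then on it, contradicting \eqref{star}. So w.h.p. $Z_M$ is not conical. Finally, $a_1,a_2,a_3,b_1,b_2$ lie on at most one non-degenerate conic, and w.h.p. it misses $a_4$ or $b_4$.
\end{proof}

\subsection{Homothetic Copies}

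For a random tuple $x$ that contains $a$ and $b$, let $\mu(x)=\#(x\mid[x])$. Let $q$ be another random point, and let $Q$ be a rule such that $Q(gx)=gQ(x)$ for all homotheties $g$. The rule may depend on $d$, and so on the windows. On the event $q\in Q(x)$, \eqref{eq:chain} and \eqref{eq:mass} give
\[\mu(x,q)=\mu(x)\,\frac{\#(q\mid x)}{\#([x,q]\mid[x])}\gtrsim\mu(x)\,\frac{\#(q\mid x)}{|Q(x)|}.\]
We say that adding $q$ \emph{costs} $|Q(x)|/\#(q\mid x)$, and that it is \emph{free} if the cost is $\lesssim1$. Deleting points other than $a,b$ is also free, by \eqref{eq:cond}.

For example, $a_2\in Q_w(b_2,b_3,b_4)$ w.h.p., and this set has size $\lesssim M$ by Lemma~\ref{lem:container}. So once $b_2,b_3,b_4$ are present, adding $a_2,a_3,a_4$ is free, and vice versa. Here and below, the condition in $Q_w(y)$ that the lines $qy_i$ are not all equal follows from \eqref{eq:light}: the line $qy_1$ has at most $E$ points, whereas $y_2$ is uniform on a much larger set.

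Lemmas~\ref{lem:rigid} and~\ref{lem:cells}(d) give $\#([x_M])\lesssim nM^{15}$. As $\#(x_M)\gtrsim n^2$, we get
\begin{equation}\label{eq:base}
\mu(x_M)\gtrsim n/M^{15}.
\end{equation}
The next lemma will bring the exponent down from $15$ to almost $1/2$.

\begin{lemma}\label{lem:step}
Let $M_1$ and $M_2$ be the powers of two nearest to $M/L$ and $L^{12}\sqrt M$. W.h.p.,
\[\mu(x_M)\gtrsim\mu(x_{M_1})\qquad\text{or}\qquad\mu(x_M)\gtrsim\mu(x_{M_2})/(L^{50}M^{1/4}).\]
\end{lemma}

\begin{proof}
In each case we start from the smaller sample $x'$, add points until $x_M$ is present, and delete the rest. Auxiliary points are set equal to $a$ whenever their definition does not apply. Neighbors are always taken for $w$.

\Case{1}{$a$ has at most $M_1$ neighbors in $A$, or $b$ has at most $M_1$ neighbors in $B$.}

By symmetry, assume the former, and let $M'=M_1$. Let $A^*$ be the set of points of $A\cap A'$ with at most $M_1$ neighbors in $A$. Given the cells, $a$ is uniform on $A\cap A'$, so $|A^*|\gtrsim M_1$ in this case. Add three independent uniform points $y=(y_1,y_2,y_3)$ of $A^*$. This is free, since they lie in $Q_{w'}(b_2',b_3',b_4')$.

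Fix $q\in B$, and list $A$ by increasing slope as seen from $q$. Two points of $A$ that are not neighbors are in the same order for all $r_t$, $t\in[w^-,w^+]$, and in the opposite order in our list. So a point listed between $a$ and some $p\in A^*$ is a neighbor of one of them, or lies between them for $r_{w'^-}$. Hence all of $A^*$ is within $4M_1$ positions of $a$. Summed over all positions in the list, the number of slopes of $w$ spanned by the surrounding $8M_1+1$ positions is $O(M_1M)$. Therefore a uniform $q\in B$ w.h.p. sees all of $A^*$ within $m=E^{O(1)}M_1$ consecutive slopes.

Choose $O(L)$ intervals $J\subset w$ of length at most $2m$, so that every interval of length at most $m$ lies in one of them. W.h.p. $b_2,b_3,b_4\in\bigcup_JQ_J(y)$. By Lemma~\ref{lem:container}, applied to $A^*$ and each $J$, this union has size $\lesssim LM_1\lesssim M$. So adding $b_2,b_3,b_4$ is free, and then so is adding $a_2,a_3,a_4$.

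\Case{2}{$a$ has more than $M_1$ neighbors in $A$, and $b$ has more than $M_1$ neighbors in $B$.}

Let $M'=M_2$, $W=\lceil L^{10}\sqrt M\rceil$ and $k=\lceil L^6\rceil$. We will attach a nearby point to each of $a$ and $b$, which restricts the position of a third point.

For $e\in T$, fix $e^+$ strictly between $e$ and the next slope of $T$. For every window, independently of everything else, choose $k$ slopes $\omega_i=e_i^+$, with $e_i$ independent and uniform in the window. All quantities $\#$ in this case are conditioned on these choices, which does not change $\mu(x_M)$ or $\mu(x')$. Our rules $Q$ may thus depend on them.

For each $i$, draw lines of slope $\omega_i$ that cut $S$ into consecutive groups of $W$ points. By vertical segments, cut each face of this arrangement into half-open, possibly unbounded \emph{trapezoids} with at most $L$ points of $S$ each. A face with $m$ points needs only $O(k+m/L)$ trapezoids. Let $\Delta(p)$ be the one containing $p$. Say that a neighbor $q$ of $p$ \emph{sees $\Delta(p)$ narrowly} if $q\notin\Delta(p)$ and all slopes from $q$ to $S\cap\Delta(p)$ lie in $w$, at most $M_2$ places from that of $qp$.

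\Claim{1}{Except with probability $O(K/L^2)$, each end of a uniformly random edge sees the trapezoid of the other end narrowly.}

Fix $a$ and $w$. Call $e\in w$ \emph{bad for $p$} if $|r_{e^+}(a)-r_{e^+}(p)|>W$. Given $\omega_1$, at most $W$ points $p$ can lie in $\Delta(a)$. One with more than $M/L^5$ bad slopes does so with probability at most $\exp(-L/2)$. We may therefore assume that at most $M/L^4$ slopes are \emph{bad}, meaning bad for some $p\in S\cap\Delta(a)$.

By \eqref{eq:light}, we may discard the edges on lines with more than $L^2$ points. Discard also those whose slope is within $M_2$ places of an end of $w$, and those for which more than half of the $M_2$ preceding slopes, or of the $M_2$ following slopes, are bad. This concerns $O(M/L^4)$ slopes, hence $O(M/L^2)$ edges at $a$.

Suppose that a remaining $b$ does not see $\Delta(a)$ narrowly, because of a point $p\in S\cap\Delta(a)$. A line turning about $b$ starts or stops separating $a$ from $p$ only at the slopes of $ba$ and $bp$. So either $p=b$, or the line of slope $e^+$ through $b$ separates them for all $M_2$ slopes $e$ on one side of $d$. Either way, $|r_{e^+}(a)-r_{e^+}(b)|\le W$ for at least $M_2/2$ slopes $e\in w$. This is possible for at most $4WM/M_2=O(M/L^2)$ points $b$. Summing over $a$ and $w$, and arguing likewise for the other end, proves the claim.

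\Claim{2}{W.h.p., a point $a^*\in S\cap\Delta(a)$ other than $a$ can be added to $x'$ at cost $\lesssim L^{13}$.}

Write $\Delta=\Delta(a)$. For each $i$, the points of $A$ of degree at most $E^2M$ have their ranks $r_{\omega_i}$ in an interval of length $\lesssim M$. So they lie in $\lesssim(kM/W)^2$ faces, which contain $\lesssim M$ points of $S$ in all. Hence $\#(\Delta\mid Z)\lesssim k^3M^2/W^2+M/L\lesssim M/L$. By Claim~1, $(\Delta,b,w)$ w.h.p. determines $w'$ up to three choices, so $\#(Z'\mid\Delta,b,Z)\lesssim1$. Therefore
\[|A'\cap\Delta|\ge\#(a\mid b,Z,\Delta,Z')\gtrsim L.\]

Let $Q=Q_{w'}(b_2',b_3',b_4')$, so that w.h.p. $a\in Q$ and $|Q|\lesssim M_2\lesssim|A'|$. Order $Q$ by abscissa, and also, for each $i$, by the intercept of the line of slope $\omega_i$. Break ties lexicographically. A \emph{canonical set} is the intersection of three dyadic intervals of positions, one for the abscissa and one each for two of the other orders. Homotheties respect this notion. Every point lies in $O(k^2\log^3|Q|)$ canonical sets, and the intersection of $Q$ with a trapezoid is a disjoint union of $O(\log^3|Q|)$ of them.

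Partition $Q$ in this way, and let $P$ be the part containing $a$. Given $Y=(Z',b_2',b_3',b_4')$, the point $a$ is uniform on $A'$. So $|A'\cap P|\gtrsim|A'\cap\Delta|\gtrsim L$, and we can pick $a^*\in A'\cap P$ other than $a$. By \eqref{eq:mass},
\[|A'|/|A'\cap P|=\#(P\mid Y)\lesssim|Q|/|P|,\]
whence $|P|\lesssim L$. Thus $a^*$ lies in the union of the canonical sets of size at most $E^{O(1)}L$ that contain $a$. This union has size $\lesssim k^2L$, which proves the claim.
\smallbreak

Add $a^*$, and similarly $b^*$. Next, let $c$ be a uniform neighbor of $a$ in $A$. When Lemma~\ref{lem:cells}(a) holds, each of the edges $\{a,c\}$ and $\{c,b\}$ takes any given value with probability $O(E^2L/n^2)$. So by Claim~1 and \eqref{eq:light}, w.h.p. $c$ sees $\Delta(a)$ and $\Delta(b)$ narrowly, and the lines $ca$ and $cb$ have at most $L^2$ points. As $c$ has more than $M_1$ equally likely values, it is w.h.p. on none of the lines $aa^*$, $bb^*$, $ab$. Consequently
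\[c\in\big(R(a,a^*)\cap R(b,b^*)\big)\setminus ab,\]
where $R(p,p^*)$ is the set of $q$ such that $qp$ and $qp^*$ have distinct slopes in $w$, at most $M_2$ places apart. We have $|R(p,p^*)|\le2MM_2$. Apply the last bound of Lemma~\ref{lem:container} to $X=A\cup B$, with $R(p)$ the union of the $R(p,p^*)$ for $p^*\in S\cap\Delta(p)$. It shows that the displayed set has size $\lesssim M\sqrt{LM_2}$. So adding $c$ costs $\lesssim L^8M^{1/4}$.

Now add two independent uniform neighbors $q_1,q_2$ of $b$ in $B$. They lie in $Q_w(a,b,c)$. Given $Z$, each value of $(a,b,c)$ has probability $\lesssim L/M^3$, so this set has size $\lesssim LM$ by Lemma~\ref{lem:container}. Each $q_i$ thus costs $\lesssim L^2$. In the same way $|Q_w(b,q_1,q_2)|\lesssim L^2M$, so each of $a_2,a_3,a_4$ costs $\lesssim L^2$. Then $b_2,b_3,b_4$ are free. The total cost is $\lesssim L^{44}M^{1/4}$.
\end{proof}

\begin{proposition}\label{prop:hom}
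W.h.p., $\#(x\mid[x],Z)\ge M^{0.43}$.
\end{proposition}

\begin{proof}
Let $f(M)=n/(\mu(x_M)M^{0.55})$. As $\delta$ and $\varepsilon/\delta$ are small, Lemma~\ref{lem:step} gives $f(M)\le\max(f(M_1),f(M_2))$ w.h.p. Iterate until the scale is below $M^{1/1000}$. This involves a bounded number of scales, all above $M^{1/3000}$. By \eqref{eq:base}, we obtain $f(M)\le M^{0.016}$, that is, $\mu(x)\ge n/M^{0.566}$. Conclude with \eqref{eq:cond} and $\#(Z\mid[x])\lesssim n/M$.
\end{proof}

\subsection{Translated Copies}

\begin{proposition}\label{prop:trans}
W.h.p., at least $M^{0.42}$ translates of $x$ lie in $A^4\times B^4$.
\end{proposition}

\begin{proof}
Put $Q(x)=Q_w(b_2,b_3,b_4)$. Call $x$ \emph{regular} if its cell is proper, $|A|\ge M/E^{C}$, $|Q(x)|\le E^{C}M$ and $|Q(x)\cap A|\ge\frac23|A|$. For a suitable absolute $C$, this holds w.h.p. If $x$ and $gx$ are regular samples of the same cell, then $g$ maps $\frac23|A|$ points of $Q(x)$ into $A$. By Lemma~\ref{lem:cosets}(a), the regular samples with a given cell and shape can be split into at most $M^{0.006}$ classes, each contained in an orbit of one of the groups $G_o$. Put each other sample in a class of its own.

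Let $G(x)$ be the group attached to the class of $x$, and write this class as $\Gamma(x)x$, with $\Gamma(x)\subset G(x)$. By Proposition~\ref{prop:hom}, $|\Gamma(x)|\ge M^{0.42}$ w.h.p. We must show that $G(x)=G_\infty$ w.h.p.

\Claim{1}{There is a fixed group $G$ such that, at every scale, $G(x)=G$ w.h.p.}

For this claim, take $x$ uniform in $A^4\times B^4$ and independent of $(a,b)$ given $Z$. On proper cells, this does not change the law of $(Z,x)$. Let $M^+$ be the largest scale not exceeding $M^{1+\delta}$, with box $A^+$ and such a sample $x^+$, and put $I=A\cap A^+$.

If $g$ is uniform in $\Gamma(x)$, then $gx$ has the same law as $x$ given the edge. So $a\in Q(gx)=gQ(x)$ w.h.p. Given the cells and the samples, $a$ is uniform on $I$. Hence, w.h.p., half of the $g\in\Gamma(x)$ satisfy $|I\cap gQ(x)|\ge\frac23|I|$. Likewise, half of the $h\in\Gamma(x^+)$ satisfy $|I\cap hQ(x^+)|\ge\frac23|I|$. For such $g$ and $h$, the map $h^{-1}g$ sends $|I|/3\gtrsim M$ points of $Q(x)$ into $Q(x^+)$. By Lemma~\ref{lem:cosets}(b), $G(x)=G(x^+)$.

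The failure probabilities are again summable, so it remains to treat the largest scale. There, w.h.p. $y=(a_1,a_2,b_1)$ is not collinear, and the set $P(x)=Q_T(y)\cup\{a_1,a_2,b_1\}$ has at most $n^{1+7\delta}$ points by Lemma~\ref{lem:container}. For $g\in\Gamma(x)$, the triple $gy$ lies in $S$, so $S\subset gP(x)$. By Lemma~\ref{lem:cosets}(b), any two samples with these properties and with $|\Gamma|\ge M^{0.42}$ have the same group. This proves the claim.

\Claim{2}{$G=G_\infty$.}

Suppose that $G=G_o$ with $o\in\R^2$. W.h.p. there is $g\ne1$ in $\Gamma(x)$. As $x$ and $gx$ are regular, $g$ maps two points of $Q(x)$ into $Q(x)$. At most $|Q(x)|^4$ points are centers of such homotheties, so adding $o$ to $x$ costs $\lesssim M^4$. By \eqref{eq:base}, $\mu(a,b,o)\gtrsim n/M^{19}$. But $\mu(a,b,o)$ is the number of edges in the orbit of $(a,b)$ under $G_o$, so some line through $o$ has that many points of $S$. Take $M=K^{O(1)}$, large enough for all this to have positive probability. We contradict \eqref{star} if $C_0$ is large.
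\end{proof}

Let $\nu_M=\#(a\mid b-a,Z_M)$ be the number of translates of the edge inside its cell. We have just seen that $\nu_M\ge M^{0.42}$ w.h.p. The next lemma uses such translates to bound the number of lengths in a typical direction.

We need it in two settings. In the first, $Z_0$ is the cell of a scale between $M$ and $M^3$, and $y$ consists of three independent uniform points of its second box. In the second, $Z_0$ is constant and $y$ consists of three independent uniform points of $S$. In both, put
\[\rho=\frac{\#(\langle a,y\rangle\mid b-a,Z_0)}{\#(y\mid Z_0)}.\]
Expanding $\#(a,y\mid b-a,Z_0)$ in two ways gives
\begin{equation}\label{eq:rho}
\#(a\mid\langle a,b,y\rangle,Z_0)=\#(a\mid b-a,Z_0)/\rho.
\end{equation}

\begin{lemma}\label{lem:lengths}
Let $Y=(\langle y\rangle,Z_0)$. On the event that $\#(a-y_1\mid Y)\le E^{O(1)}\#(a\mid b,Z_0)$ and $\nu_M\ge L\rho$, we have $\#(b-a\mid d,Z_0)\lesssim M$.
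\end{lemma}

\begin{proof}
Given $Y$, the point $u=y_1$ is uniform on a set $U$ and independent of the edge. Let $z=a-u$. By the first hypothesis,
\[\#(u\mid Y,z,b)=\frac{\#(a,b\mid Z_0)\,|U|}{\#(z,b\mid Y)}\gtrsim|U|.\]
Let $w$ be the window of scale $M$, and put $m=\#(u\mid Y,z,b,w)$. This is the number of $u'\in U$ such that $(z+u',b)$ is an edge with the same $Z_0$ and with slope in $w$. In particular $m\le\deg_wb\lesssim M$.

Repeat the derivation of \eqref{eq:rho} with $Z_M$ added to the conditioning. With \eqref{eq:cond} and Lemma~\ref{lem:cells}(b), it gives $\#(a\mid\langle a,b,y\rangle,Z_0,Z_M)\gtrsim\nu_M/\rho\ge L$. The left side counts the vectors $v$ such that $u+v\in U$ and $(a+v,b+v)$ has the same cells as $(a,b)$. The cells being proper, $(a+v,b)$ has them too. So $m\gtrsim L$.

Let $\mathcal K_w$ be the cone of non-zero vectors pointing to the right with slope in $[w^-,w^+]$, and let $k=|U\cap(b-z-\mathcal K_w)|$. These cones are disjoint, so $\#(w\mid Y,z,b)\lesssim|U|/k$ by \eqref{eq:mass}. Hence $k\lesssim m$.

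For any $j$, at most $2j|U|$ ordered pairs $(u,u')$ lie in a translate of $-\mathcal K_w$ with at most $j-1$ points of $U$. To see this, take coordinates $\xi_1,\xi_2$ in which the closures of these translates are lower left quadrants, and say $\xi_1(u')\le\xi_1(u)$. Then $u'$ is among the $j$ lowest points of $U\cap\{\xi_1\le\xi_1(u)\}$.

Now let $u'$ be a conditionally independent copy of $u$ given $(Y,z,b,w)$. Since $\lceil\log_2k\rceil$ w.h.p. lies in a range of size $O(\log M)$, the last remark gives $\#(u,u'\mid Y,w)\lesssim k|U|$. By \eqref{eq:light} and $m\gtrsim L$, w.h.p. the slope $d'\in w$ of $b-a-(u'-u)$ differs from $d$. Then $u'-u$, $d$ and $d'$ determine $b-a$. Therefore
\[\#(b-a\mid Z_0)\,|U|\,m\lesssim\#(b-a,u,u'\mid Y)\lesssim\#(d\mid Z_0)\,k|U|\,M,\]
and the lemma follows from $k\lesssim m$.
\end{proof}

\begin{proposition}\label{prop:nu}
W.h.p., $\nu_M\ge M^{0.55}$.
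\end{proposition}

\begin{proof}
Take $Z_0=Z_M$ and $y=(b_2,b_3,b_4)$. On the event $\nu_M<M^{0.55}$, Proposition~\ref{prop:trans} and \eqref{eq:rho} give $\rho\le M^{0.13}$ w.h.p. At the scale $M'$ nearest to $M^{0.4}$, we have $\nu_{M'}\ge M^{0.16}$ w.h.p. The first hypothesis of Lemma~\ref{lem:lengths} holds because $a\in Q_w(y)$ and $|Q_w(y)|\lesssim|A|$. That lemma, at scale $M'$, gives $\#(b-a\mid Z_M)\lesssim M\cdot M^{0.4}$. So $\nu_M=|A||B|/\#(b-a\mid Z_M)\gtrsim M^{0.6}$, and w.h.p. our event does not occur.
\end{proof}

\subsection{Main Theorem}

What matters in Proposition~\ref{prop:nu} is that the exponent exceeds $1/2$.

\begin{theorem}\label{thm:dichotomy}
There is an absolute constant $C_0$ with the following property. Let $K\ge2$, and let $S$ be a set of $n$ points of $\R^2$ with at most $Kn$ directions. Then $|S-S|\le K^{C_0}n$, or some conic, possibly degenerate, contains at least $n/K^{C_0}$ points of $S$.
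\end{theorem}

\begin{proof}
Assume \eqref{star}, and suppose that $D=|S-S|/n>K^{C_0}$. Note that $D\le n$. In this proof, an event is \emph{likely} if its probability tends to $1$ as $C_0\to\infty$, uniformly in $S$ and $K$. The notation $X\lesssim Y$ now means that $X\le D^{O(\varepsilon)}Y$ is likely. We only use boundedly many scales, all between $D^{1/20}$ and $D$, so the earlier results remain true in this sense.

Let $Z_0$ be constant, and let $y$ be uniform in $S^3$. By \eqref{star}, it is likely that no three of $a,b,y_1,y_2,y_3$ are collinear. Let $Q$ be the rule of Lemma~\ref{lem:container} for $R(p)=(p+S-S)\setminus\{p\}$. It commutes with translations. With $N=Kn$ and $\Lambda=D$, that lemma gives $|Q(y)|,|Q(a,b,y_1)|\lesssim n$. As $a\in Q(y)$ is likely, so is the first hypothesis of Lemma~\ref{lem:lengths}.

Let $\lambda=\#(b-a\mid d)$. By \eqref{eq:light}, $\#(a,b\mid d)\lesssim n$, so $\#(d)\gtrsim n$ and $\lambda\lesssim D$.

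\Claim{1}{Let $D^{0.1}\le\ell\le D^{1.01}$. If $\lambda\le\ell$ is likely, then $\rho\lesssim\sqrt\ell$, and $\lambda\le\ell^{0.96}$ is likely.}

Let $V$ consist of the values of $b-a$ for which $\lambda\le\ell$, and their opposites. Then $|V|\le2Kn\ell$. The pairs $\{a,y_1\}$ and $\{b,y_1\}$ are almost uniform, so it is likely that $y_1\in((a+V)\cap(b+V))\setminus ab$. This set has size $\lesssim n\sqrt\ell$, by Lemma~\ref{lem:container} with $R(p)=p+V$. It is also likely that $y_2,y_3\in Q(a,b,y_1)$. Hence $\rho\lesssim\sqrt\ell$.

Let $M$ be the power of two nearest to $\ell^{0.95}$. It is a scale, since $\ell^{0.95}\le n^{0.96}$. By Proposition~\ref{prop:nu}, it is likely that $\nu_M\ge\ell^{0.52}\ge L\rho$. Lemma~\ref{lem:lengths} gives $\lambda\lesssim\ell^{0.95}$, which proves the claim.
\smallbreak

Starting from $\ell=D^{1.01}$, at most $60$ applications show that $\lambda\le D^{0.1}$ is likely, and one more gives $\rho\lesssim D^{0.05}$. Let $U=\{v:y+v\in S^3\}$. By \eqref{eq:rho},
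\[|U|\ge\#(a\mid\langle a,b,y\rangle)=\frac{\#(a,b)}{\#(d)\,\lambda\rho}\gtrsim\frac n{D^{0.15}}.\]
On the other hand, $S-U\subset Q(y)\cup\{y_1,y_2,y_3\}$ when $y$ is not collinear, so $|S-U|\lesssim n$. By Ruzsa's inequality, $Dn\le|S-U|^2/|U|\lesssim D^{0.15}n$. This is impossible if $C_0$ is large.
\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $K\ge2$, and let $S$ be a set of $n$ points of $\R^2$ with at most $Kn$ directions and at most $n/2$ points on any line. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $|S-S|\le K^Cn$.
\item[(ii)] There are a point $o$, a set $V$ of at most $K^C$ vectors and a set $\Pi\subset\R\setminus\{0\}$ with $|\Pi/\Pi|\le K^Cn$, such that $S\subset\{o+tv:t\in\Pi,\ v\in V\}$.
\item[(iii)] All but at most $K^C$ points of $S$ lie on a non-degenerate conic, and the set $X$ of points on it satisfies $|X+X|\le K^Cn$ for its group law.
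\end{enumerate}
Conversely, $n$ points satisfying (i), (ii) or (iii) have at most $K^{3C}n$ directions.
\end{theorem}

\begin{proof}
For the converse, note that in (ii) the direction of $tv-t'v'$ depends only on $v$, $v'$ and $t/t'$. The other two cases are clear.

Write $\kappa$ for quantities of the form $K^{O(1)}$. If $n\le\kappa$, then (i) holds. By Theorem~\ref{thm:dichotomy}, two cases remain.

\Case{1}{A non-degenerate conic contains $n/\kappa$ points of $S$.}

By Lemma~\ref{lem:conic}, it contains all but $\kappa$ of them. The sums of distinct points correspond to directions, so $|X+X|\le Kn+n$. This is (iii).

\Case{2}{A line contains $n/\kappa$ points of $S$.}

Take this line as the horizontal axis, and let $X\subset\R$ be the set of points on it. Let $T'$ be the set of inverse slopes of the non-horizontal directions of $S$. Each of the at least $n/2$ points $q=(q_1,q_2)\in S$ off the axis gives a map $g_q(x)=(q_1-x)/q_2$ from $X$ to $T'$. Pencils of these maps correspond to collinear points. So by Proposition~\ref{prop:rich}(a), a second line contains $n/\kappa$ points of $S$ off the axis.

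If the two lines are parallel, let $G$ be the group of translations of $\R$. If they meet, put the origin at their intersection, remove $0$ from $X$, and let $G$ be the group of maps $x\mapsto tx$, $t\ne0$. The cosets $g_qG$ correspond to the horizontal lines in the first situation, and to the lines through the origin in the second. Thus the second line provides $H\subset G$ with $|H|\ge n/\kappa$ and $|HX|\le Kn$.

For all $q$ and all $h\in H$, the graph of $g_qh^{-1}$ contains $|X|$ points of $HX\times T'$. By Szemer\'edi--Trotter, there are at most $\kappa n$ such graphs. Each coset $g_qG$ accounts for $|H|$ of them. So $S$ lies on $\kappa$ horizontal lines, or on $\kappa$ lines through the origin.

In the first situation, the set $X_i$ of abscissas on each line other than the axis satisfies $|X_i-X|\le Kn$. Ruzsa's inequality bounds $|X-X|$ and all $|X_i-X_j|$ by $\kappa n$, which gives (i). In the second, the set $X_i$ of non-zero ordinates on each such line satisfies $|X_i/X|\le Kn$. The same argument gives (ii), with $\Pi=X\cup\bigcup X_i$ and $0\in V$.
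\end{proof}

\begin{corollary}
Let $S$ be a set of $n$ points with at most $Kn$ directions, $K\ge2$.
\begin{enumerate}
\item[(a)] There is $\alpha=\alpha(K)>0$ such that some possibly degenerate conic contains $n^\alpha$ points of $S$.
\item[(b)] If no non-zero vector is a difference of points of $S$ in more than two ways, then some possibly degenerate conic contains $n/K^{O(1)}$ points of $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:dichotomy}, we may assume that $|S-S|\le K^{C_0}n$. In (b), this forces $n\le K^{O(1)}$. For (a), we may take $n$ large. Freiman's theorem \cite[Chapter~5]{TaoVu} puts $S$ in a proper generalized arithmetic progression of rank $r=O_K(1)$ and size $O_K(n)$. Its longest side has length at least $n^{1/r}$, so some line parallel to that side contains $\Omega_K(n^{1/r})$ points of $S$.
\end{proof}

\end{document}
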